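# Condensation Fraction of a Trapped Bose Gas near the Transition without a Fitted Parameter

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a harmonically trapped Bose gas, the finite size and interaction shifts of the condensation temperature have the same order when the scattering length is of order $N^{-1/2}$ in trap units. We treat this regime rigorously from the many-body Hamiltonian, for repulsive potentials of finite range including hard spheres. We locate the transition with an error small compared with one level spacing. The two known shifts add, and there is no third shift of the Tsallis type proposed by Biswas. Across the transition the largest occupation number rises from $O(N^{1/3})$ to order $N^{1/2}$, and we find its exact asymptotic value. The term that was previously fitted to experiment is replaced by the chemical potential of a Gross–Pitaevskii condensate.

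---

Consider bosons of mass $m$ in an isotropic harmonic trap of frequency $\omega$, in equilibrium at temperature $t$ and chemical potential $\mu$. We use units $\hbar=m=\omega=k_B=1$ and put $\beta=1/t$. The one-particle Hamiltonian is $h=-\frac12\Delta+V$ with $V=|x|^2/2$. Two atoms interact through $v_a(x)=a^{-2}v(x/a)$. Here $v\ge0$ is radial, bounded outside a possible hard core, zero for $|x|>R_0$, and of scattering length 1. The relevant lengths are the scattering length $a$, the thermal wavelength $\sim t^{-1/2}$, the oscillator length 1, and the cloud radius $\sim t^{1/2}$. In the grand canonical Gibbs state, $N$ denotes the mean particle number and $\gamma$ the one-particle density matrix. The condensate number $N_0$ is the largest eigenvalue of $\gamma$.

In the thermodynamic limit the ideal gas condenses at $t_0=[N/\zeta(3)]^{1/3}$. Biswas [1] proposed the corrected formula

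$$N-N_0=\zeta(3)t^3+\tfrac32\zeta(2)t^2+4.93\,a\,t^{7/2}+\frac{6\zeta(4)}{\alpha}t^2. \tag{1}$$

The second term is the finite size correction of the ideal gas [2], and the third is the Hartree–Fock correction [3]. The last comes from a postulated Tsallis statistics. Its constant $\alpha$ was fitted to experiments, and its theoretical determination was left open. Mean-field theory also predicts that the thermal cloud keeps growing with the chemical potential of the condensate [4], and this has been observed [5].

These interaction corrections are not proved in [1,3,4]. Deuchert, Seiringer and Yngvason [6] proved $N_0=N-\zeta(3)t^3+o(N)$ below the transition for $a\sim N^{-1}$, and named the corrections as an open problem. Deuchert and Seiringer [7] derived a temperature shift for smooth forces whose range is the size of the whole cloud. For the uniform dilute gas there are upper bounds on the critical temperature [8,9], and a recent proof of condensation at sufficiently low positive temperature [10]. None of these results resolves the $t^2$ terms of (1).

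The three corrections in (1) are comparable when $at^{3/2}$ is of order one. For the two experiments discussed in [1], $at_0^{3/2}$ is about 1.7 and 1.1. We therefore define

$$G=4\pi a\,t^{3/2},\qquad e_T=\frac{\zeta(3/2)\,G}{(2\pi)^{3/2}},\qquad \nu=\mu-2e_T, \tag{2}$$

and let $t\to\infty$ while $\mu$ converges and $G$ converges to a positive number. The same letters denote the limits. For $\nu>3/2$ let $\varphi$ be the unique positive $L^2$ solution of the Gross–Pitaevskii equation [11]

$$(h+G\varphi^2)\varphi=\nu\varphi, \tag{3}$$

and for $\nu\le3/2$ put $\varphi=0$. Write $M=\int\varphi^2$ and $A=G\int\varphi^4$. We shall prove that

$$N_0=t^{3/2}\,[M+o(1)],\qquad\text{with } N_0=O(t)\ \text{ if }\nu<3/2, \tag{4}$$

$$N=\zeta(3)t^3+\zeta(2)\,\nu\,t^2+C_1\,a\,t^{7/2}+o(t^2). \tag{5}$$

For $\nu>3/2$, the occupation of the orbital $\hat\varphi=\varphi/\sqrt M$ also satisfies (4). The constant is that of [3]:

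$$C_1=\sqrt{8/\pi}\,\big[\zeta(2)\zeta(\tfrac32)-S\big]\approx4.93,\qquad S=\sum_{k,l\ge1}\frac{1}{k^{1/2}\,l^{3/2}\,(k+l)^{3/2}}. \tag{6}$$

The form of these equations is what Hartree–Fock theory suggests. What is new is their proof for the many-body system.

The proof separates short Feynman loops, which form the thermal cloud, from long ones, which form the condensate. For the ideal gas this picture is established in [12]. We estimate the weight of the long loops relative to the interacting gas of short loops, so that the much larger free energy of the cloud cancels exactly. Cutting the long loops open then gives (4), and counting the short ones gives (5). Constants $C,c>0$ are independent of $\beta$, and $O(\beta^\infty)$ means smaller than every power of $\beta$.

We begin with the Feynman–Kac representation [13]. Let $z=e^{\beta\mu}$, and let $q_s$ and $g_s$ be the kernels of $e^{-sh}$ and $e^{s\Delta/2}$. Let $\mathbb W^s_{xy}$ be the Wiener measure on paths from $x$ to $y$, of total mass $g_s(x,y)$. A path of duration $k\beta$ consists of $k$ *strands* of duration $\beta$. Given the paths, each pair of strands independently *collides* with probability

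$$\xi(\sigma,\sigma')=1-\exp\Big[-\int_0^\beta v_a(\sigma(s)-\sigma'(s))\,ds\Big].$$

Let $e^{-U(\Omega)}$ be the probability of no collision within a family $\Omega$. Let $e^{-U(\Omega,\Omega')}=1-\xi(\Omega,\Omega')$ be the probability of none between two families. The partition function is $\sum_n\frac1{n!}\int e^{-U}d\mathcal L^{\otimes n}$, where

$$\mathcal L(d\omega)=\sum_{k\ge1}\frac{z^k}{k}\,dx\,\mathbb W^{k\beta}_{xx}(d\omega)\,e^{-\int V}. \tag{7}$$

We call $x$ the root of the loop. Put $\vartheta(\omega)=\mathbb E\,e^{-U(\omega)-U(\omega,\mathrm{gas})}\le1$. The mean number of loops in $d\omega$ is $\vartheta(\omega)\mathcal L(d\omega)$, and

$$\gamma(x,y)=\sum_{k\ge1}z^k\int \mathbb W^{k\beta}_{xy}(d\omega)\,e^{-\int V}\vartheta(\omega)\ \ge0. \tag{8}$$

Likewise, the $m$th factorial moment of the occupation of an orbital $f\ge0$ is $m!$ times the corresponding expression with $m$ open paths, each integrated against $f(x)f(y)$.

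A loop is *short* if $k\le t$ and *long* otherwise. Let $\mathcal L_s$ be $\mathcal L$ restricted to short loops, and let $\mathbb E_s$ refer to the interacting gas of short loops alone. A family $\Omega$ of long loops and open paths has the effective weight

$$w(\Omega)=e^{-U(\Omega)}\,\mathbb E_s\,e^{-U(\Omega,\mathrm{gas})}.$$

Let $Z\ge1$ be the partition function of long loops with this weight. If $\bar x$ is the centre of mass of a loop, then $\int V\ge k\beta|\bar x|^2/2$. Integration over $\bar x$ shows that, for the shapes of $k$-loops, $k\mathcal L$ is at most $z^k(k\beta)^{-3}$ times the law of a free Brownian loop.

Next we find the collision probability of two strands. In *scaled units*, lengths are divided by $\sqrt\beta$ and times by $\beta$. The scattering length becomes $\bar a=G\beta/4\pi$ and the range becomes $\ell=R_0\bar a$. The difference of two independent Brownian bridges is a bridge from some $X$ to some $Y$, with kernel $P_s(X)=(4\pi s)^{-3/2}e^{-|X|^2/4s}$. For $X,Y\ne0$ its collision probability $u$ satisfies

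$$\frac{u}{G\beta}\to u_0=\int_0^1\frac{P_s(X)P_{1-s}(Y)}{P_1(X-Y)}\,ds, \tag{9}$$

$$u\le C\beta\,e^{C|X-Y|}\,[\,y(X)+y(Y)\,],\qquad y(X)=\frac{e^{-|X|}}{|X|}. \tag{10}$$

Note that $y\in L^1\cap L^2$. The integrand in (9) is the density of the bridge at the origin at time $s$. Hence $u_0$ has integral 1 over $X$ at fixed $X-Y$.

To prove (9), let $s_*$ be the time at which the free relative motion $X_s$ is killed by the potential. The probability $\varpi(X)$ of ever being killed is at most $\ell/|X|$. Outside the range it equals $\bar a/|X|$, by the definition of the scattering length. The Markov property gives

$$\mathbb P_X(s_*\le s)=\varpi(X)-(P_s*\varpi)(X)+\mathbb E_X[\varpi(X_s);\,s_*\le s].$$

By the strong Markov property at $s_*$, the last term has integral $O(\bar a^2)$ over $0<s<2$. The first two terms, divided by $4\pi\bar a$, tend to $\int_0^sP_{s'}(X)\,ds'$. The left side is monotone in $s$, so the law of $s_*$ divided by $4\pi\bar a$ converges weakly to $P_s(X)\,ds$ on $[0,1]$. Now (9) follows from $|X_{s_*}|\le\ell$ and

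$$u\,P_1(X-Y)=\mathbb E_X[P_{1-s_*}(X_{s_*}-Y);\,s_*<1].$$

For (10) we may assume $|X|,|Y|\ge2\ell$. Put $X'=|X|-\ell$ and $Y'=|Y|-\ell$. The hitting time of the ball of radius $\ell$ has density $(\ell/|X|)\,4\pi X'P_s(X')$. The first passage densities $4\pi X'P_s(X')$ add their arguments under convolution in time. Therefore

$$u\,P_1(X-Y)\le\frac{\ell}{|X|}\int_0^1 4\pi X'P_s(X')P_{1-s}(Y')\,ds\le2\ell\Big(\frac1{|X|}+\frac1{|Y|}\Big)P_1(X'+Y').$$

Finally $(X'+Y')^2-|X-Y|^2\ge4(|X|+|Y|)-C(1+|X-Y|)$, which gives (10).

We also need double collisions to be rare. Call a strand *regular* if its unscaled diameter is at most $\beta^{1/4}$ and it moves at most $a\beta^{-1/20}$ in any time interval of length $a^2$. A bridge with displacement at most $\beta^{1/3}$ is irregular with probability $O(\beta^\infty)$. Irregular strands of short loops have total mass $O(\beta^\infty)$. Two regular strands can collide only if they are within $3a\beta^{-1/20}$ at a multiple of the time $a^2$. The density of short-loop strands at any time is at most $\sum_{k\le t}z^kq_{k\beta}(x,x)\le C\beta^{-3/2}$. So for regular $\sigma$,

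$$\kappa(\sigma):=\int\mathcal L_s(d\eta)\sum_{\sigma'\in\eta}\xi(\sigma,\sigma')\le C\frac{\beta}{a^2}\,(a\beta^{-1/20})^3\beta^{-3/2}\le C\beta^{17/20}. \tag{11}$$

Now take finitely many bridges with fixed scaled endpoints, with distinct starting points and distinct final points. *Two different pairs both collide with probability $o(\beta)$.* For disjoint pairs this follows from independence. For pairs $(\sigma,\sigma')$ and $(\sigma,\sigma'')$, the hitting density above shows that $\sigma$ and $\sigma''$ come within range at scaled times outside $[\delta,1-\delta]$ with probability at most $C\delta\beta$. Given a regular $\sigma$, they do so inside this interval with probability at most $C_\delta\beta^{17/20}$, by the argument for (11). The joint probability is thus at most $C\delta\beta+C_\delta\beta^{37/20}$, and $\delta$ is arbitrary.

We can now remove the interactions among short loops. Let $\mathbb E'$ refer to an interacting gas with any loop measure $\mathcal L'\le\mathcal L_s$. Put $\theta(\eta)=e^{-U(\eta)}\big(1-\sum_{\sigma\in\eta}\kappa(\sigma)\big)_+$. Then

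$$e^{-\int\xi(\Omega,\eta)\,\mathcal L'(d\eta)}\ \le\ \mathbb E'e^{-U(\Omega,\mathrm{gas})}\ \le\ e^{-\int\theta(\eta)\,\xi(\Omega,\eta)\,\mathcal L'(d\eta)}. \tag{12}$$

Indeed, differentiate the logarithm of the partition function with measure $(1-s\,\xi(\Omega,\cdot))\mathcal L'$ in $s\in[0,1]$. The result is $-\int\xi(\Omega,\eta)\vartheta_s(\eta)\mathcal L'(d\eta)$, with $\vartheta_s$ the factor $\vartheta$ of that gas. Its intensity is at most $\mathcal L_s$, so a union bound gives $\theta\le\vartheta_s\le1$. Integration over $s$ proves (12).

These facts combine into a local estimate. Let $\Omega$ be a finite family of bridges as above, with scaled endpoints measured from a point $x_\beta$ such that $\sqrt\beta\,x_\beta\to r$. Let $\mathcal A$ consist of the loops with at most $K$ strands, all regular, rooted in a fixed bounded scaled set around $x_\beta$. Then

$$\liminf\frac1{G\beta}\,\mathbb E\Big[1-e^{-U(\Omega)-\int_{\mathcal A}\theta\,\xi(\Omega,\eta)\mathcal L_s(d\eta)}\Big]\ \ge\ \sum_{\text{pairs in }\Omega}u_0+I_{\mathcal A}. \tag{13}$$

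Here $I_{\mathcal A}$ is the sum of $u_0$ over pairs formed by a strand of $\Omega$ and a strand of a loop. It is integrated over free $l$-loops, $l\le K$, rooted in the given set with intensity $\rho_l(r)/l$, where

$$\rho_l(r)=(2\pi l)^{-3/2}e^{-l|r|^2/2}.$$

As the set increases to $\mathbb R^3$, each strand of $\Omega$ contributes $\sum_{l\le K}\rho_l(r)$ to $I_{\mathcal A}$.

To prove (13), call the integral in the exponent $F$. For regular $\Omega$, (11) gives $F=o(1)$. The bracket is then at least $1-e^{-U(\Omega)}+(1-o(1))e^{-U(\Omega)}F$. Also $\theta=(1-o(1))e^{-U(\eta)}$ on $\mathcal A$. Keep only the events in which exactly one pair collides. By (9) and the estimate for double collisions, each has probability $G\beta u_0+o(\beta)$. Fatou's lemma, applied to the endpoints of the strands of $\eta$, gives (13).

We turn to an upper bound on $w(\Omega)$, using a path version of the cell method of Lieb and Yngvason [14]. Fix continuous functions of compact support, $\varrho\ge0$ and $0\le\chi\le1$, and put $W=G\varrho+2e_T\chi$. Fix also $\varepsilon>0$ and $D>0$. We shall then choose integers $K$, $L$, $m_0$ large, in this order.

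Cut every curve, starting from its root or initial point, into *pieces* of $K$ strands. Given the cut points, the pieces are independent. A piece is *tame* if its scaled displacement is at most $D\sqrt K$. Divide space into cubes of scaled side $L$. A tame piece is *active* if it starts in a cube meeting the support of $W$, at scaled distance at least $\sqrt L$ from the faces.

We keep only the interior strands of active pieces, that is, all but the first and the last. We keep only their collisions with strands assigned to the same cube, and with the loops $\mathcal A$ rooted in that cube. By (12), this bounds the conditional mean of $w$ by a product over cubes.

Consider a cube with $m$ active pieces. We average the right side of (13), with $r=0$, over the endpoints of their interior strands. There are three contributions.

(i) Two strands $d$ steps apart in one piece contribute a quantity tending to $(2\pi d)^{-3/2}$ as $K\to\infty$, uniformly over tame pieces. So each piece contributes at least $(1-\varepsilon/2)Ke_T/G$. This is the exchange term.

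(ii) The short loops contribute at least $(1-\varepsilon/2)Ke_T/G$ per piece, once $K$ and then $L$ are large. This is the direct term.

(iii) Let $\psi_{i,s}$ be the sum of the position densities of the interior strands of piece $i$ at time $s$. Different pieces contribute
$$\tfrac12\int_0^1\Big(\big\|\textstyle\sum_i\psi_{i,s}\big\|_2^2-\sum_i\|\psi_{i,s}\|_2^2\Big)ds.$$
Each $\psi_{i,s}$ has mass $K-2$, almost all inside the cube when $L$ is large. The Gaussian form of the densities gives $\|\psi_{i,s}\|_2^2\le C\sum_{j,j'\le K}(j+j')^{-3/2}\le C\sqrt K$. By Cauchy–Schwarz the contribution is at least $(1-\varepsilon)m^2K^2/2L^3-Cm\sqrt K$.

For large $K$ the term $Cm\sqrt K$ is absorbed by (i). Hence, for $m\le m_0$ and small $\beta$, the factor of the cube is at most

$$\exp\Big\{-(1-2\varepsilon)\beta\Big[\frac{Gm^2K^2}{2L^3}+2e_TmK\Big]\Big\}. \tag{14}$$

This is uniform in the cubes and cut points. Otherwise we could take a violating sequence along which the scaled cut points converge relative to the cube. The joint densities of the interior endpoints would converge pointwise, and Fatou's lemma with (13) would give a contradiction. The trap plays no role here, since $e^{-\int V}=1-o(1)$ on regular pieces in a bounded region.

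If $m>m_0$, form $\lfloor m/m_0\rfloor$ groups of $m_0$ pieces and keep only collisions within groups. The groups are independent and contain at least half of the pieces. Each obeys (14) with $m=m_0$ and without the $e_T$ term. For large $m_0$, the factor of the cube is then at most $\exp(-mK\beta\sup W)$.

Let $\varrho_c$ be the maximum of $\varrho$ on the cube. In (14) we use $m^2K^2/2L^3\ge mK\varrho_c-L^3\varrho_c^2/2$. We then multiply over cubes and average the exponent over translations of the grid. A tame piece with $W(x_i)>0$ at its starting point $x_i$ is active for a fraction $(1-2/\sqrt L)^3\ge1-\varepsilon$ of the translations. With $W'=(1-3\varepsilon)W$ we obtain, for every family of curves,

$$\mathbb E[w\mid\text{cut points}]\le\exp\Big\{(1+o(1))\frac G2t^{1/2}\!\int\!\varrho^2-K\beta\sum_{i\ \rm tame}W'(x_i)\Big\}. \tag{15}$$

The right side of (15) describes independent curves. Each piece has the kernel

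$$T(x,y)=z^Kq_{K\beta}(x,y)\,e^{-K\beta W'(x)\mathbf 1_{\rm tame}}.$$

Let $T_0$ be the same kernel without the indicator. Schur's test gives $\|T-T_0\|\le CK\beta\,\pi_D$, where $\pi_D$ is the probability that a standard Gaussian vector is longer than $D$.

Fix $0<\tau<1/2$, and let $b$ be a multiple of $K$ with $b\beta\to\tau$. A *block* of $b$ strands has kernel $B=T^{b/K}$. Expand $B-T_0^{b/K}$ telescopically. In each term one of the two outer factors has duration at least $\tau/3$, and so has bounded Hilbert–Schmidt norm. Thus $\|B-T_0^{b/K}\|_{HS}\le C_\tau\pi_D$. By dominated convergence in the Feynman–Kac formula, $T_0^{b/K}\to e^{-\tau(h+W'-\mu)}$ in the same norm.

Now let $\varrho\ge0$ be any bounded continuous function in $L^2$, and approximate it from below by functions of compact support. Take $\chi$ close to 1, $\varepsilon$ small and $D$ large. For every $\varepsilon'>0$ and small $\beta$ we get

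$$\|B-e^{-\tau H_\varrho}\|_{HS}\le\varepsilon',\qquad H_\varrho=h+G\varrho-\nu. \tag{16}$$

Apart from the first term of the exponent in (15), a curve of $jb+i$ strands, $0\le i<b$, has weight at most $B^jz^iq_{i\beta}$. Long loops have $j\ge2$, and $\mathrm{Tr}(B^jq_{i\beta})\le\|B\|_{HS}^2\|B\|^{j-2}$. So if $\|B\|$ stays below 1, the sum over all long loops contributes a bounded factor. In particular $Z$ is finite. An open path, integrated against $f(x)f(y)$ with $\|f\|_2=1$, contributes at most $b\,e^{|\mu|b\beta}/(1-\|B\|)$.

We next prove the matching lower bound

$$\ln Z\ge\tfrac12A\,t^{1/2}-o(t^{1/2}). \tag{17}$$

It is trivial for $\nu\le3/2$. For $\nu>3/2$, the operator $H=h+G\varphi^2-\nu$ has the simple lowest eigenvalue 0, with eigenfunction $\hat\varphi$. Comparison with $q_s$, and the spectral gap, give for $Q_s=e^{-sH}$

$$Q_s(x,y)\le C(1+s^{-3/2}),\qquad |Q_s(x,y)-\hat\varphi(x)\hat\varphi(y)|\le Ce^{-c(s+|x|^2+|y|^2)}\quad(s\ge1). \tag{18}$$

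Also $\hat\varphi\le Ce^{-c|x|^2}$. Keep in $Z$ only one long loop, of $n=\lfloor Mt^{3/2}\rfloor$ strands $\sigma_i$ with starting points $x_i$. Give it the probability law defined by $Q$. Since $\mathrm{Tr}\,Q_{n\beta}\ge1$, (12) gives

$$Z\ge\frac1n\,e^{(2e_T+o(1))n\beta}\ \mathbb E\Big[e^{G\int\varphi^2(\omega(s))\,ds}\,e^{-U(\omega)}\prod_ie^{-\kappa(\sigma_i)}\Big].$$

Two strands at cyclic distance $d\le n/2$ collide with probability

$$p_d\le(1+o(1))\int g_\beta(x_0,x_1)\,g_\beta(x_d,x_{d+1})\,u\;Q_{(d-1)\beta}(x_1,x_d)\,Q_{(n-d-1)\beta}(x_{d+1},x_0).$$

From (9), (10), (18) and dominated convergence we read off three bounds:

- $p_d\le G\beta[(2\pi d)^{-3/2}+o(1)]$ for fixed $d$;
- $p_d\le C\beta(d^{-3/2}+\beta^{3/2})$ for all $d$;
- $p_d\le G\beta^{5/2}[\int\hat\varphi^4+Ce^{-cd\beta}+o(1)]$ uniformly for $d\beta\ge2$.

Similarly, the short $l$-loops contribute at most $C\beta l^{-3/2}$ to $\mathbb E\kappa(\sigma_i)$, and at most $G\beta[(2\pi l)^{-3/2}+o(1)]$ for fixed $l$. Summation gives

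$$n\sum_{d\le n/2}p_d+\sum_i\mathbb E\kappa(\sigma_i)\le2e_Tn\beta+\tfrac12A\,t^{1/2}+o(t^{1/2}). \tag{19}$$

Put $Y_i=\sum_{j\ne i}y((x_i-x_j)/\sqrt\beta)$. Then $\mathbb EY_i^2\le C$. To see this, note that three points cut the loop into three arcs. The longest supplies an integrable Gaussian factor by (18). Each other arc, of $d$ steps, has scaled kernel at most $C(d^{-3/2}+\beta^{3/2})$, whose sum over $d\le n$ is bounded. The two relative positions give $\|y\|_1^2$. The diagonal terms are treated in the same way with $\|y\|_2^2$.

Consequently, with probability tending to 1, the following hold for all $i$: $Y_i\le t^{4/5}$, $|x_i|\le t^{1/10}$, and $|x_{i+1}-x_i|\le\sqrt\beta(\ln t)^{3/4}$. Condition on such points $x_i$. The strands are then independent, with densities at most 2 relative to Brownian bridges.

We declare three kinds of events bad: a collision, an irregular strand, and the deletion of $\sigma_i$, performed with probability $1-e^{-\kappa(\sigma_i)}$. By (10) and (11), the bad events involving any given strand have total probability at most $t^{-1/5+o(1)}$.

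We use the Lovász local lemma [15]. It states that if each event $E$ is independent of the family of events outside a set $\Gamma(E)$, and $\mathbb P(E)\le\lambda_E\prod_{E'\in\Gamma(E)}(1-\lambda_{E'})$ with $0\le\lambda_E<1$, then all events fail with probability at least $\prod(1-\lambda_E)$. Here $\Gamma(E)$ consists of the events sharing a strand with $E$, and $\lambda_E=(1+t^{-1/10})\mathbb P(E)$ is admissible. So no bad event occurs with conditional probability at least $\exp[-(1+o(1))\sum_E\mathbb P(E)]$.

On regular strands, $G\int\varphi^2(\omega)\,ds=G\beta\sum_i\varphi^2(x_i)+o(t^{1/2})$. This sum is $O(t^{1/2})$ and has mean $(A+o(1))t^{1/2}$. Jensen's inequality over the admissible points $x_i$, together with (19), proves (17).

We can now bound $N_0$ from above. Since $\gamma$ has a nonnegative kernel, it suffices to consider normalized $f\ge0$. By Jensen's inequality, the $m$th factorial moment of the occupation of $f$ is at least $(\langle f,\gamma f\rangle-m)_+^m$. Hence (15) and (16) give

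$$(N_0-m)_+^m\le\frac{C\,m!}{Z}\Big[\frac{b\,e^{|\mu|b\beta}}{1-\|B\|}\Big]^m\exp\Big\{(1+o(1))\frac G2t^{1/2}\!\int\!\varrho^2\Big\}. \tag{20}$$

If $\nu<3/2$, take $\varrho=0$ and $m=1$. This gives $N_0=O(t)$.

If $\nu=3/2$, take $\varrho=\delta e^{-|x|^2}$ and $m=\lceil\delta^2t^{1/2}\rceil$. Then $H_\varrho\ge c\delta$, so $N_0\le C\delta\,t^{3/2}$ for every small $\delta$ and sufficiently large $t$.

If $\nu>3/2$, take $\varrho=(1+\delta)\varphi^2$. The lowest eigenvalue of $H_\varrho$ is $\delta A/M+O(\delta^2)$. With $\varepsilon'=\tau\delta^2$, the square bracket in (20) is at most $t\,e^{|\mu|\tau}M(1+O(\delta))/(\delta A)$. By (17), the exponential divided by $Z$ is at most $\exp\{t^{1/2}[\delta A+O(\delta^2)]\}$. Choose $m=\lceil\delta At^{1/2}\rceil$ and take the $m$th root. Stirling's formula gives

$$\limsup N_0/t^{3/2}\le Me^{|\mu|\tau}(1+O(\delta)).$$

Letting $\delta\to0$ and then $\tau\to0$ proves the upper bound in (4).

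For the lower bound, let $\nu>3/2$, and let $f\ge0$ be continuous, nonzero and of compact support. Put $F(x,y)=f(x)f(y)/q_\tau(x,y)$. Let $\Sigma$ be the sum, over all full blocks of all long loops, of $F$ evaluated at the two ends of the block.

Inserting $e^{-s\Sigma}$ multiplies the kernel $B$ pointwise by $e^{-sF}$. Take $\varrho=(1-\delta)\varphi^2$. By first order perturbation theory, the symmetric kernel $e^{-\tau H_\varrho}(x,y)\,e^{-sF(x,y)}$ has norm

$$1+\frac{\tau\delta A-sJ}{M}+O(\delta^2+s^2),\qquad J=\iint\varphi(x)\,F(x,y)\,Q_\tau(x,y)\,\varphi(y).$$

For $s=\tau\delta A(1+\sqrt\delta)/J$ and small $\delta$, this is less than 1. Taking $\varepsilon'$ small, (15)–(17) give

$$\mathbb E\,e^{-s\Sigma}\le\exp\{-t^{1/2}[\delta A-O(\delta^2)]\}.$$

Jensen's inequality, followed by $\delta\to0$, yields $\liminf\mathbb E\Sigma/t^{1/2}\ge J/\tau$.

The weight of a loop is unchanged when its root is moved by a multiple of $\beta$. So each of its $\lfloor k/b\rfloor$ blocks contributes to $\mathbb E\Sigma$ as much as the first. Discard all collisions involving that block, which can only increase the weight. What remains is an open path of (8). Because of the factor $1/k$ in (7),

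$$\mathbb E\Sigma\le\frac{z^b}{b}\iint F(x,y)\,q_{b\beta}(x,y)\,\gamma(y,x)=\frac{e^{\mu\tau}+o(1)}{\tau t}\,\langle f,\gamma f\rangle. \tag{21}$$

Since $H-h$ is a bounded potential, $Q_\tau\ge e^{-C\tau}q_\tau$ pointwise, and so $J\ge e^{-C\tau}\langle f,\varphi\rangle^2$. Letting $\tau\to0$ gives

$$\liminf\langle f,\gamma f\rangle/t^{3/2}\ge\langle f,\varphi\rangle^2.$$

Now let $f$ increase to $\hat\varphi$. This completes the proof of (4), including the statement about $\hat\varphi$.

It remains to count the particles. The same cutting argument bounds the mean number of strands in long loops by $z^b\,\mathrm{Tr}(q_{b\beta}\gamma)\le CN_0=O(t^{3/2})$.

The long loops stay in the ball of radius $t^{1/10}$ with probability $1-O(\beta^\infty)$. To see this, cut out a strand that leaves the ball, together with $j=\lfloor t/4\rfloor$ strands on each side. Then use $(q_{j\beta}\gamma q_{j\beta})(x,y)\le CN_0e^{-c(|x|^2+|y|^2)}$ and the Gaussian tail of the strand. The short loops that come within range of this ball contain $O(t^{3/2}t^{3/10})=o(t^2)$ strands.

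Without collisions the short loops would contain

$$\sum_{k\le t}\frac{e^{k\beta\mu}}{[2\sinh(k\beta/2)]^3}=\zeta(3)t^3+\zeta(2)\mu t^2+O(t\ln t)$$

strands. Collisions remove $\mathcal D=\int k\,(1-\vartheta(\eta))\,\mathcal L_s(d\eta)$ of them. We claim that

$$\frac{\mathcal D}{t^2}\to G\sum_{k\ge1}\int dr\,\rho_k(r)\Big[k\sum_{l\ge1}\rho_l(r)+\frac k2\sum_{d=1}^{k-1}\Big(\frac{k}{2\pi d(k-d)}\Big)^{3/2}\Big]. \tag{22}$$

For the upper bound, collisions with long loops contribute $o(t^2)$ by the preceding estimates. The rest of $1-\vartheta(\eta)$ is at most $\sum_{\text{pairs in }\eta}\xi+\sum_{\sigma\in\eta}\kappa(\sigma)$, as in [8].

In a free $k$-loop, take two strands at cyclic distance $d\le k/2$. Given their displacements, their scaled separation is Gaussian with variance at least $(d-1)/2$. So (10) bounds their collision probability by $C\beta d^{-3/2}$. For $d=1$ the same bound follows from $y\in L^2$. Also, $\kappa$ has mean at most $C\beta$. The centre of mass bound now shows that the $k$-loops contribute at most $C(k\beta)^{-3}k\beta=Ct^2/k^2$, which is summable. For fixed $k$, put the root at $r/\sqrt\beta$. Dominated convergence with (9) and (10) gives the $k$th term of (22).

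For the lower bound, condition on long loops that stay in the ball. The short loops then form a gas with a measure $\mathcal L'\le\mathcal L_s$. For $r\ne0$ and small $\beta$, this measure equals $\mathcal L_s$ on the set $\mathcal A$ around $r/\sqrt\beta$. Apply (12), (13) and Fatou's lemma to the $k$-loops rooted there. Then let $K$ and the set of roots increase. This gives the same limit and proves (22).

The two terms of (22) are equal, because $\rho_k\,[k/(2\pi d(k-d))]^{3/2}=\rho_d\,\rho_{k-d}$. Hence

$$\mathcal D/t^2\to2G\sum_{k,l}k\int\rho_k\rho_l=2G(2\pi)^{-3/2}S.$$

Substituting $\mu=\nu+2e_T$ proves (5) and (6).

We finally express the result in terms of $N$ and the temperature. Let $N\to\infty$, with $at_0^{3/2}$ tending to a positive number and $t-t_0$ converging. Since $N$ increases continuously with $\mu$, equation (5) shows that $\mu$ converges. It also gives

$$\nu=\frac32+\frac{3\zeta(3)}{\zeta(2)}(t_c-t)+o(1),$$

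where

$$\frac{t_c-t_0}{t_0}=-\frac{\zeta(2)}{2\zeta(3)^{2/3}}N^{-1/3}-\frac{C_1}{3\zeta(3)^{7/6}}\,aN^{1/6}\approx-0.728\,N^{-1/3}-1.326\,aN^{1/6}. \tag{23}$$

Let $\mathcal M(\nu)=\int\Phi^2$, where $\Phi>0$ solves $(h+4\pi\Phi^2)\Phi=\nu\Phi$, and put $\mathcal M=0$ for $\nu\le3/2$. Rescaling (3), we obtain from (4) the condensation fraction

$$\frac{N_0}{N}=\frac1{Na}\Big[\mathcal M\Big(\frac32+\frac{3\zeta(3)}{\zeta(2)}(t_c-t)\Big)+o(1)\Big]. \tag{24}$$

At any fixed distance above $t_c$ we have $N_0=O(N^{1/3})$. At any fixed distance below it, $N_0$ has order $N^{1/2}$. So (23) locates the transition with relative error $o(N^{-1/3})$. Near the onset, $\mathcal M\simeq\sqrt{\pi/2}\,(\nu-3/2)$, which gives $N_0\simeq2.75\,(t_c-t)/a$.

Let $\mu_{GP}$ be the inverse of $\mathcal M$, with $\mu_{GP}(0)=3/2$. For $t\le t_c$ in this window, the correct form of (1) is

$$N-N_0=\zeta(3)t^3+\tfrac32\zeta(2)t^2+C_1at^{7/2}+\zeta(2)\big[\mu_{GP}(N_0a)-\tfrac32\big]t^2+o(t^2). \tag{25}$$

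The question left open in [1] therefore has a definite answer in this regime. An additional term of order $t^2$ does exist, and ordinary quantum statistics produces it. Its coefficient is not a constant:

$$\frac{6\zeta(4)}{\alpha}\quad\text{must be replaced by}\quad\zeta(2)\big[\mu_{GP}(N_0a)-\tfrac32\big].$$

This vanishes at the transition, so it lowers the condensation fraction without shifting $t_c$. A finite constant $\alpha$ would move $t_c$ by $2\zeta(4)/(\alpha\zeta(3))$ level spacings, which (23) and (24) exclude. Formula (1) would also give a condensate of order $N^{2/3}$ in this window, which is too large by a factor of order $N^{1/6}$.

Our statements are asymptotic and carry no rate of convergence, so we make no claim about the size of the remainder at experimental particle numbers. They concern the grand canonical ensemble and do not include the dipolar forces of chromium. The extension to the canonical ensemble, and the rounding of the onset within $o(1)$ of $t_c$, are not treated here.

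---

[1] S. Biswas, *More accurate theory for Bose–Einstein condensation fraction*, arXiv:cond-mat/0701450.

[2] S. Grossmann and M. Holthaus, Phys. Lett. A **208**, 188 (1995); W. Ketterle and N. J. van Druten, Phys. Rev. A **54**, 656 (1996).

[3] S. Giorgini, L. P. Pitaevskii and S. Stringari, Phys. Rev. A **54**, R4633 (1996).

[4] M. Naraschewski and D. M. Stamper-Kurn, Phys. Rev. A **58**, 2423 (1998); F. Dalfovo, S. Giorgini, L. P. Pitaevskii and S. Stringari, Rev. Mod. Phys. **71**, 463 (1999).

[5] N. Tammuz et al., Phys. Rev. Lett. **106**, 230401 (2011).

[6] A. Deuchert, R. Seiringer and J. Yngvason, Commun. Math. Phys. **368**, 723 (2019).

[7] A. Deuchert and R. Seiringer, *Semiclassical approximation and critical temperature shift for weakly interacting trapped bosons*, arXiv:2009.00992.

[8] R. Seiringer and D. Ueltschi, Phys. Rev. B **80**, 014502 (2009).

[9] P. T. Nam, T. T. Nguyen, I. Stuhl and Y. Suhov, *A refined upper bound on the critical temperature for dilute Bose gases*, arXiv:2611.21916.

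[10] OpenAI, *Bose–Einstein condensation at positive temperature in the dilute hard-sphere gas*, preprint (2026), github.com/openai/math.

[11] E. H. Lieb, R. Seiringer and J. Yngvason, Phys. Rev. A **61**, 043602 (2000).

[12] W. König, Q. Vogel and A. Zass, arXiv:2312.07481; T. Bai, W. König and Q. Vogel, arXiv:2408.02270.

[13] J. Ginibre, in *Statistical Mechanics and Quantum Field Theory*, edited by C. DeWitt and R. Stora (Gordon and Breach, 1971).

[14] E. H. Lieb and J. Yngvason, Phys. Rev. Lett. **80**, 2504 (1998).

[15] N. Alon and J. H. Spencer, *The Probabilistic Method* (Wiley), Lemma 5.1.1.
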